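\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[all]{xy}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[subsubsection]{Definition}
\numberwithin{equation}{section}

\newcommand{\sssec}{\subsubsection}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\Oe}{\mathcal O_E}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Q}{\mathbb Q}
\newcommand{\He}{\mathsf H}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Cht}{Cht}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Eis}{Eis}
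\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\HH}{HH}

\begin{document}

\title[Effective finiteness for stacks of shtukas]{Effective finiteness for the integral cohomology of stacks of shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Xue proved that the cuspidal cohomology of a stack of shtukas with $\mathbb Z_\ell$-coefficients is of finite type, and that the whole cohomology is of finite type over a local Hecke algebra. We make both theorems effective. One Harder--Narasimhan truncation contains the cuspidal cohomology and generates the whole cohomology, for all $\ell$ and in all degrees. Its size is linear in the genus, the level and the weight, and this order of growth is optimal.

The main step is to show that every deep Harder--Narasimhan stratum splits off the cohomology.
\end{abstract}

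\maketitle

\section*{Introduction}

Fix a smooth projective geometrically connected curve $X$ of genus $g$ over $\Fq$ and a finite subscheme $N\subset X$, and put $X^\circ=X\smallsetminus N$. Fix a split connected reductive group $G$ over $\Fq$. Our coefficients are the integers $\Oe$ of a finite extension $E$ of $\Q_\ell(\sqrt q)$, where $\ell\nmid q$. Let $I$ be a finite set and let $W$ be a representation of $\wh G^I$ on an $\Oe$-module of finite type.

For a geometric point $\ov x$ of $(X^\circ)^I$, we write $H^j$ for the fiber at $\ov x$ of the cohomology sheaf $\mc H^{j,\,\Oe}_{G,N,I,W}$ of the stack of shtukas, as defined in \cite{X3}. It is the inductive limit of the cohomology groups $H^{j,\le\mu}$ of the Harder--Narasimhan truncations, which are $\Oe$-modules of finite type. If $\ov x$ avoids the graphs of the nonzero powers of Frobenius, the constant term morphisms define a submodule $H^{j,\mathrm{cusp}}\subset H^j$.

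The two main theorems of \cite{X3} say that $H^{j,\mathrm{cusp}}$ is of finite type over $\Oe$, and that $H^j$ is of finite type over the spherical Hecke algebra $\mathscr H_u$ at any place $u$ of $X^\circ$. The versions with $E$-coefficients are in \cite{X1} and \cite{X2}. In each case one shows that a single truncation $H^{j,\le\mu}$ is enough. The coweight $\mu$ is produced by the ascending chain condition (\cite{X3} Lemma 3.2.9), inside an induction on the rank. So it comes with no bound, and it may vary with $\ell$ and $j$. The later papers \cite{X4} and \cite{EX} describe how $H^j$ varies with $\ov x$, and do not bound $\mu$. For automorphic forms ($I=\emptyset$) a bound follows from reduction theory, as in Harder's theorem (\cite{Ha} Theorem 1.2.1).

We prove such a bound for all $I$ and $W$. For a coweight $\lambda$, let $\|\lambda\|$ be the maximum of $|\langle\lambda,\beta\rangle|$ over the roots $\beta$ of $G$. Put
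\[
|W|=\sum_{i\in I}\big(1+\max\|\lambda_i\|\big),\qquad h=1+g+\deg N+|W|,
\]
where the maximum is over the weights $(\lambda_i)_{i\in I}$ of $W$. We say that $\mu$ is \emph{$b$-deep} if $\langle\mu,\alpha\rangle\ge b$ for every simple root $\alpha$.

\begin{thm}[proved in Section \ref{sec-main}]\label{thm-main}
There is a constant $c_G$, depending only on the root datum of $G$, such that the following holds for all $q,X,N,\ell,E,I,W,j,\ov x$ and all $c_Gh$-deep $\mu\in\wh\Lambda^{+,\Q}_{G^{\mathrm{ad}}}$.

(a) The morphism $H^{j,\le\mu}\to H^j$ is injective, and its image is a direct summand.

(b) This summand contains $H^{j,\mathrm{cusp}}$, whenever the latter is defined.

(c) If $\mu$ is $c_G(h+\deg u)$-deep, then $H^j=\mathscr H_u\cdot H^{j,\le\mu}$.

(d) $H^j$ is a direct sum of cyclic $\Oe$-modules, each isomorphic to a direct summand of $H^{j,\le\mu}$.
\end{thm}

Parts (b) and (c) contain the two theorems of \cite{X3}. Part (d) sharpens the corollary of \cite{X3} that the torsion of $H^j$ has bounded order: the orders that occur are exactly those that occur in $H^{j,\le\mu}$.

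In Section \ref{sec-strata} we compare a deep stratum with a stack of shtukas for a Levi subgroup, following \cite{X1} and keeping track of the constants. The difficulty lies in the connecting morphisms between the strata. Sections \ref{sec-eis} and \ref{sec-split} show that they vanish, as they do for $\Bun_G$ with rational coefficients by Atiyah and Bott \cite{AtB}.

\begin{thm}[Theorem \ref{thm-split}]
Let $\mu$ be $c_Gh$-deep. The restriction morphism from the cohomology complex of $\Cht^{\le\mu}$ at $\ov x$ to that of the closed stratum attached to a maximal parabolic subgroup has a section in the derived category of $\Oe$-modules.
\end{thm}

The section is an Eisenstein series on the cohomology of stacks of shtukas. We obtain it by viewing this cohomology as a trace of Frobenius, as in \cite{AGKRRV}. The geometric Eisenstein functor commutes with the Hecke functor of $W$ only up to a filtration, namely the filtration of $W$ as a representation of the dual parabolic subgroup $\wh P$. A generic element of $\wh P$ splits this filtration, with a denominator whose degree is linear in $|W|$. After taking the trace, this splitting gives a morphism on cohomology.

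Several ingredients come from earlier work. Section \ref{ssec-DP} is an integral form of the Drinfeld--Pl\"ucker formalism of Gaitsgory and Raskin (\cite{Ga} Section 6), whose parabolic version is in \cite{DL} and \cite{FH}, combined with an argument of Arkhipov and Bezrukavnikov \cite{AB}. Section \ref{ssec-adj} adapts the contraction argument of Drinfeld and Gaitsgory (\cite{DG1}, \cite{DG2}) to level structures. The idea of turning equivariant functions on the dual group into operators on cohomology comes from \cite{La} and \cite{XZ}.

In Section \ref{sec-lower} we prove lower bounds.

\begin{prop}\label{prop-lower}
In Theorem \ref{thm-main} (b), the depth of $\mu$ must grow at least linearly in each of $g$, $\deg N$ and $|W|$. In (c), it must grow at least linearly in $|W|$ and in $\deg u$. This happens already in semisimple rank one.
\end{prop}

We do not determine the best value of $c_G$, and we do not treat non-split groups.

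\subsection*{Notations and conventions}

\sssec{}
We follow the notation of \cite{X3} and work over $k=\ov{\mathbb F}_q$, unless stated otherwise. All constants $c$, and all constants implied by $O(\cdot)$, depend only on the root datum of $G$. ``For $\mu$ deep'' means ``for $\mu$ $ch$-deep, with $c$ large enough''. In each proof $c$ is chosen last, and the constants in $O(\cdot)$ do not depend on it.

\sssec{}
The group $\Xi$ of \cite{X3} acts freely on the set of degrees. So $\Cht^{\le\mu}/\Xi$ is a finite disjoint union of truncations $\Cht^{\le\tilde\mu}$ of fixed degree, where $\tilde\mu\in\wh\Lambda_G^{+,\Q}$ lifts $\mu$. In Sections \ref{sec-strata}--\ref{sec-split} we use these truncations and forget $\Xi$.

The \emph{type} of a bundle is its Harder--Narasimhan coweight. Fix an integer $r=O(1)$ such that all types map to $\frac1r\wh R_{G^{\mathrm{ad}}}$, where $\wh R_{G^{\mathrm{ad}}}$ is the coroot lattice. We assume that $\mu$ also maps to this lattice. Rounding $\mu$ down to the lattice preserves the truncation and changes the depth by $O(1)$.

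\sssec{}
Given a simple root $\alpha$, let $P=MU$ be the standard maximal parabolic subgroup such that $\alpha$ is not a root of $M$, and let $P^-=MU^-$ be its opposite. Fix a dominant $\omega$ in the coroot lattice with centralizer $M$.

Put $\deg\lambda=\langle\lambda,2\rho_G-2\rho_M\rangle$. This defines the degree of an $M$-bundle, and a grading $V=\bigoplus V_n$ on each representation $V$ of $\wh M$. We denote by $\wh P=\wh M\wh U$ the parabolic subgroup of $\wh G$ whose unipotent radical \emph{lowers} the degree. Representations are of finite type over $\Oe$, and we call them free if they are free over $\Oe$.

\sssec{}
We put $\Lambda=\Oe/\ell^s$, for an arbitrary $s\ge1$. We write $D(\mc X)$ for the derived $\infty$-category of \'etale $\Lambda$-modules on a stack $\mc X$ (\cite{LZ}). Complexes with $\Oe$-coefficients are sent to it by $\otimes^L\Lambda$.

\tableofcontents

\section{Deep Harder--Narasimhan strata}\label{sec-strata}

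\subsection{Cohomology of a deep stratum}

This subsection is a quantitative form of \cite{X1} Section 4.

\sssec{}\label{gap}
For $H=M,P,P^-$, let $\Bun_H^{\le\mu}$ classify the $H$-bundles whose induced $M$-bundle has type $\le^M\mu$. Let $\Bun_G^{S(\mu)}\subset\Bun_G^{\le\mu}$ be the closed substack where the type is $\le^M\mu$. Its complement is $\Bun_G^{\le\mu-\check\alpha/r}$. We use the same superscripts for stacks of shtukas, and for their cohomology complexes $\mc H_G^{\le\mu}$, $\mc H_G^{S(\mu)}$, $\mc H_M^{\le\mu}$ on $(X^\circ)^I$.

The \emph{gap} of an $M$-bundle of type $\lambda$ is $\langle\lambda,\alpha\rangle$. It is at least $\langle\mu,\alpha\rangle$ if $\lambda\le^M\mu$. We use two standard facts (\cite{Sch}, \cite{X1} Section 4).

(i) Suppose that the $M$-bundle of a $P$-bundle has type $\lambda$ and positive gap. Then the induced $G$-bundle has type $\lambda$, and its $P$-reduction is induced by the canonical reduction. If $\langle\mu,\alpha\rangle>0$, then $\Bun_P^{\le\mu}\to\Bun_G^{S(\mu)}$ is a finite universal homeomorphism.

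(ii) If a bundle in $\Bun_M^{\le\mu}$ is modified with $M$-dominant relative positions $\theta_1,\dots,\theta_m$, the result lies in $\Bun_M^{\le\mu+\sum\theta_a}$. So its gap is at least $\langle\mu,\alpha\rangle-\sum\|\theta_a\|$.

\begin{lem}\label{lem-borel}
An $M$-bundle of type $\lambda$ has a Borel reduction whose degree differs from $\lambda$ by a combination of simple coroots with coefficients $O(g)$.
\end{lem}

\begin{proof}
The canonical reduction brings us to a semistable bundle under a Levi subgroup $L$. Every Borel reduction then has degree $\lambda'\le^L\lambda$. Choose one with $\langle\lambda',2\rho_L\rangle$ maximal. By Riemann--Roch, a vector bundle $\mc V$ of rank two has a line subbundle $\mc L$ with $2\deg\mc L-\deg\mc V\ge-2g$. Apply this to the $\mathbb P^1$-bundle attached to a simple root $\beta$ of $L$. By maximality, $\langle\lambda',\beta\rangle\ge-2g$. So $\lambda'-\lambda+2g\check\rho_L$ is dominant and lies in the span of the coroots of $L$. Hence $0\le^L\lambda-\lambda'\le^L2g\check\rho_L$.
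\end{proof}

\sssec{}\label{vanishing}
The groups $U$ and $U^-$ have central filtrations whose graded pieces are representations $\mf u_n$ and $\mf u_n^-$ of $M$. Let $D$ be an effective divisor, and twist these representations by an $M$-bundle of gap at least $\deg D+c(1+g)$. Filtering by line bundles with Lemma \ref{lem-borel}, we obtain
\[
H^1(X,\mf u_n(-D))=0,\qquad H^0(X,\mf u_n^-)=0 .
\]

\begin{prop}\label{prop-stratum}
For $\mu$ deep, the following holds over all of $(X^\circ)^I$.

(a) $\Bun_P^{\le\mu}\to\Bun_G^{\le\mu}$ is a closed immersion. A modification bounded by $W$ between two bundles of $\Bun_G^{S(\mu)}$ respects their $P$-reductions.

(b) $\Cht_{G,N}^{S(\mu)}$ is the disjoint union of the translates of $\Cht_{P,N}^{\le\mu}$ by $G(\mc O_N)/P(\mc O_N)$.

(c) The constant term morphism is an isomorphism from $\mc H_G^{S(\mu)}$ to a direct sum of copies of $\mc H_M^{\le\mu}$, indexed by $G(\mc O_N)/P(\mc O_N)$.
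\end{prop}

\begin{proof}
(a) The morphism is finite and radicial by \ref{gap} (i), and unramified by \ref{vanishing}. Transport the $P$-reduction through the modification. By \ref{gap} (ii) its gap stays positive, so it is the canonical one.

(b) By (a), the position of the $P$-reduction along $N$ is a Frobenius-fixed point of $G_N/P_N$. Here $G_N$ and $P_N$ are the Weil restrictions from $N$.

(c) The constant term morphism comes from the morphism $\pi_!i^*\mc F_G\to\mc F_M$ of \cite{X3} 2.3.1. Every arrow in its definition is an isomorphism, except the trace map of a smooth morphism $\pi_d$. The target of $\pi_d$ involves jets along a divisor $D=\sum d_ix_i$. Enlarging $D$ replaces this target by a gerbe over it with connected unipotent band, and the trace map of such a gerbe is an isomorphism. So we may take $d_i=1+\max\|\lambda_i\|$, which gives $\deg D=|W|$.

A geometric fiber of $\pi_d$ classifies two pieces of data. The first is a $P$-bundle $\mc P_1$ with prescribed $M$-bundle and prescribed restriction to $N+D$. It determines a modification $\mc P_0$. The second is an isomorphism $\mc P_1\simeq{}^\tau\mc P_0$, prescribed on the $M$-bundles and on $N$. By \ref{vanishing}, the $\mc P_1$ form the classifying stack of a connected unipotent group, and the isomorphisms form an affine space. So the fiber has the cohomology of a point, and the trace map is an isomorphism.
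\end{proof}

\subsection{Variation with the paws}

\begin{defi}
A sheaf of $\Lambda$-modules on $(X^\circ)^I$ is \emph{good} if it is a union of lisse subsheaves and the monodromy of each simple subquotient factors through $\pi_1(X^\circ_k)^I$. A complex is good if its cohomology sheaves are.
\end{defi}

Good complexes are stable under cones, direct summands and filtered colimits.

\begin{thm}[Xue]\label{thm-xue}
The complex $\varinjlim_\mu\mc H_G^{\le\mu}\otimes^L\Lambda$ is good.
\end{thm}

\begin{proof}
For $E$-coefficients this is the main theorem of \cite{X4}, where the integral version is also stated; see also \cite{EX}. The proof rests on the Eichler--Shimura relations, which hold integrally by \cite{X3} Section 7.2. We recall it. We work on $\Cht/\Xi$. By d\'evissage, we may assume that $W$ is an external product of free representations. Let $\mc H$ be a cohomology sheaf.

Let two paws vary and fix the others at a geometric point. We claim that the specialization morphism between the generic point of the diagonal and that of the surface is bijective. A germ $a$ at either point extends to a germ at a closed point whose first coordinate lies over a place $v$. Let $\Theta$ be the $(\deg v)$-th power of the first partial Frobenius morphism. By the Eichler--Shimura relation, the germs $\Theta^na$ satisfy a monic linear recurrence whose coefficients are endomorphisms of $\mc H$.

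If $a$ vanishes generically, its support contains only finitely many Frobenius translates of the diagonal. So $\Theta^na$ vanishes at the generic point of the diagonal for $n\ll0$, and then for all $n$ by the recurrence. This proves injectivity. For any $a$, the recurrence shows that the germs $\Theta^na$, $n\ge0$, extend simultaneously across all but finitely many translates of the diagonal. So $a$ extends across the diagonal. This proves the claim.

Now let one paw vary, with generic point $\ov\eta$, and let $x$ be a closed point. Create two paws at $x$, move one of them to $\ov\eta$ by specialization and the claim, and annihilate it with the original paw. By the zigzag identities, this inverts the specialization morphism $\mc H_x\to\mc H_{\ov\eta}$ (\cite{X4} Sections 3 and 4). Moving one coordinate at a time shows that all specialization morphisms on $(X^\circ)^I$ are bijective. So $\mc H$ is a union of lisse subsheaves. The statement on monodromy follows from \cite{X3} Section 8.2.
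\end{proof}

\sssec{}\label{chain}
Given $\mu$, choose a sequence $\mu=\mu_0\le\mu_1\le\cdots$ such that each $\mu_{n+1}-\mu_n$ is $\frac1r$ times a simple coroot, and each $\mu_n$ is within $O(1)$ of the ray $\mu+\mathbb R_{\ge0}\check\rho$. It is cofinal. If $\mu$ is deep, so are all the $\mu_n$.

\begin{lem}\label{lem-good}
For $\mu$ deep, $\mc H_G^{\le\mu}\otimes^L\Lambda$ and $\mc H_G^{S(\mu)}\otimes^L\Lambda$ are good.
\end{lem}

\begin{proof}
We use induction on the semisimple rank. For a torus, this is Theorem \ref{thm-xue}. The second complex is good by Proposition \ref{prop-stratum} (c) and the induction hypothesis. Applying this along the sequence of \ref{chain}, we see that the cone of $\mc H_G^{\le\mu}\to\varinjlim_n\mc H_G^{\le\mu_n}$ is good after $\otimes^L\Lambda$. Theorem \ref{thm-xue} finishes the proof.
\end{proof}

\section{Eisenstein kernels}\label{sec-eis}

In this section and the next, the simple root $\alpha$ is fixed and all sheaves have $\Lambda$-coefficients.

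\subsection{Kernels and traces}

\sssec{}\label{kernels}
A \emph{kernel} $K:\mc X\to\mc Y$ is an object of $D(\mc X\times\mc Y)$. Kernels are composed by $*$-pullback, tensor product and $!$-pushforward, and they form a $2$-category. A morphism of stacks $f$ gives kernels $f^*$ and $f_!$. For $K:\mc X\to\mc X$, put $\Tr(K)=R\Gamma_c(\mc X,K|_{\mathrm{diag}})$. Base change gives $\Tr(KL)\simeq\Tr(LK)$, naturally in $K$ and $L$. If $K$ depends on a parameter in a scheme, then $\Tr(K)$ is a complex on that scheme.

We call $K$ \emph{adjointable} if it has a right adjoint $K^\vee$ in this $2$-category. For each stack $\mc T$, the functor $K\circ-:D(\mc T\times\mc X)\to D(\mc T\times\mc Y)$ preserves colimits, so it has a right adjoint. The kernel $K$ is adjointable if and only if these right adjoints commute with precomposition by kernels. Hence adjointable kernels are stable under cones, as well as under composition.

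For a closed immersion $i$ and an open immersion $\jmath$, we have $(i^*)^\vee=i_*$ and $(\jmath_!)^\vee=\jmath^*$. If $\jmath_!K$ is adjointable, then so is $K$, and $K^\vee=(\jmath_!K)^\vee\jmath_!$.

\sssec{}\label{stackB}
A level structure destroys the automorphisms used in the contraction argument. We restore them as follows. For $H=G,M,P,P^-$, put
\[
\mc B_H=[\Bun_{H,N}/\Gm],
\]
where $\Gm$ acts on the level structure through the cocharacter $(q-1)\omega$. We write $F$ for the Frobenius endomorphism of any of these stacks.

A representation $V$ of $\wh G$ or $\wh M$ gives a Hecke kernel $\He_{V,x}$ on $\mc B_G$ or $\mc B_M$, with parameter $x\in X^\circ$. It is monoidal in $V$. So it is adjointable if $V$ is free, with right adjoint $\He_{V^*,x}$. We normalize it so that a weight $\theta$ of $V$ adds $\theta$ to the degree. The opposite convention twists $W$ by the Chevalley involution, which preserves $|W|$.

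Let $I$ be a singleton. Restrict $\He_W$ to $\mc Z\times\mc Z$, for a locally closed substack $\mc Z\subset\mc B_G$ defined over $\Fq$. By Lang's theorem, $\Tr(\He_WF_!)$ is computed on the quotient of the stack of shtukas lying in $\mc Z$ by $\Gm(\Fq)$. This group acts trivially, because of the factor $q-1$. Therefore
\begin{equation}\label{eq-trace}
\Tr(\He_{W,x}F_!)=R\Gamma_c(\Cht|_{\mc Z,\,x},\mc F_W\otimes^L\Lambda)\otimes R\Gamma_c(B\Fq^\times,\Lambda).
\end{equation}
The second factor has $\Lambda$ as a direct summand. The same formula holds for $M$, and for several paws.

\subsection{Representations of the dual parabolic subgroup}\label{ssec-DP}

Let $\Eis:\mc B_M\to\mc B_G$ be the kernel of the correspondence $\mc B_M\leftarrow\mc B_P\to\mc B_G$, shifted by $[-n](-n/2)$ on the $M$-bundles of degree $n$.

\begin{prop}\label{prop-Phi}
There is an exact $\Oe$-linear functor
\[
\Phi:D^b(\Rep\wh P)\to D(\mc B_M\times\mc B_G\times X^\circ)
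\]
with $\Phi_x(\one)=\Eis$, together with natural isomorphisms
\[
\Phi_x(V\otimes Q\otimes V')\simeq\He_{V,x}\,\Phi_x(Q)\,\He_{V',x},\qquad
F_!\,\Phi_x(Q)\simeq\Phi_{F(x)}(Q)\,F_!
\]
for $V\in\Rep\wh G$ and $V'\in\Rep\wh M$. Tensor products are derived.
\end{prop}

We construct $\Phi$ over $\Fq$. The second isomorphism is then automatic.

\sssec{}
Let $\ov{G/U}$ be the affine closure of $G/U$. Following \cite{BG}, consider the ind-stack classifying a point $x\in X^\circ$, a $G$-bundle and an $M$-bundle with level structures, and a section over $X\smallsetminus x$ of the associated twist of $\ov{G/U}$. We require the section to lie generically in $G/U$ and to be the base point along $N$. Let $\mc Y$ be the quotient by $\Gm$, acting on both level structures.

Modifications at $x$ give an action $V\star-$ of the free representations of $\wh G\times\wh M$ on $D(\mc Y)$. The $!$-pushforward to $\mc B_M\times\mc B_G\times X^\circ$ turns this action into composition with Hecke kernels. Let $\Delta\in D(\mc Y)$ be the extension by zero from $\mc B_P\times X^\circ$ of the shifted constant sheaf that defines $\Eis$.

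Let $\mc Y^0$ classify an $M$-bundle, a modification of it at $x$, and a lift of the modified bundle to $P$, again with level structures and modulo $\Gm$. It maps to $\mc Y$. Its image is the locus where the section lies in $G/U$ on all of $X\smallsetminus x$. Write $\gr$ for the $*$-pullback to $\mc Y^0$. For a representation $V$ of $\wh M$, let $\mc S(V)$ be the pullback of its Satake sheaf to $\mc Y^0$, with the shift and twist attached above to the $P$-bundle.

We embed $\wh M\subset\wh P$ diagonally in $\wh G\times\wh M$. In particular, representations of $\wh G\times\wh M$ are graded.

\begin{lem}\label{lem-gr}
Let $V$ and $V'$ be free representations of $\wh G\times\wh M$.

(a) The stalks of $V\star\Delta$ vanish outside the image of $\mc Y^0$, and $\gr(V\star\Delta)\simeq\mc S(V|_{\wh M})$, naturally in $V$.

(b) Suppose that $V$ has degrees $\le0$. Then the space of morphisms $V\star\Delta\to\Delta$ is discrete, and such a morphism is determined by its image under $\gr$. Each $\wh M$-invariant form $\xi:V\to\one$ is the image of a morphism $\epsilon_\xi$.

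(c) In the situation of (b), $\gr(V'\star\epsilon_\xi)=\Id_{V'}\otimes\xi$.
\end{lem}

\begin{proof}
(a) The first claim holds because a modification at $x$ changes nothing away from $x$. Let $V=V_G\boxtimes V_M$. By base change, $\gr(V\star\Delta)$ is the pullback of the convolution of $\mc S_{M,V_M}$ with the normalized constant term of $\mc S_{G,V_G}$. This is $\mc S(V_G\otimes V_M)$, by the compatibility of geometric Satake with constant terms (\cite{BR} Proposition 15.2, recalled in \cite{X3} Section 2.2).

For general $V$, the composition factors of $V\otimes\Lambda$ are external products. So $\gr(V\star\Delta)$ is again the pullback of a perverse sheaf. The isomorphism extends to $V$ by choosing a presentation by sums of external products.

(b) The boundary of $\mc B_P\times X^\circ$ in $\mc Y$ lies in Drinfeld's compactification. At a boundary point, the saturated $P$-reduction has strictly larger degree than the given $M$-bundle (\cite{BG} Section 1.3). By (a), $V\star\Delta$ vanishes there. So morphisms $V\star\Delta\to\Delta$ can be computed on $\mc B_P\times X^\circ$. On this stack, up to a common shift, $\Delta$ is a sheaf in degree $0$, while $V\star\Delta$ is a stalk of a perverse sheaf and lies in degrees $\le0$. This gives discreteness. Since $\mc B_P\times X^\circ$ is closed in $\mc Y^0$, the same computation gives the morphisms $\gr(V\star\Delta)\to\gr\Delta$. The other claims follow.

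(c) Filter $\gr(V'\star V\star\Delta)$ by the change of degree caused by the modification attached to $V$. Base change identifies the graded pieces with the $\mc S(V'\otimes V_n)$. The morphism $\gr(V'\star\epsilon_\xi)$ is the projection to the piece $n=0$, followed by $\Id\otimes\xi$. It remains to see that, under (a), this is the filtration by the $V'\otimes V_{\le n}$, with the obvious graded pieces.

By naturality we may assume that $V$ and $V'$ are external products. Place them at two points of $X^\circ$ and form the same filtration over $(X^\circ)^2$. Its graded pieces are fusion products. So all its terms are perverse and universally locally acyclic, and morphisms between them are determined off the diagonal. Off the diagonal, the assertion is the K\"unneth formula. This suffices, because the tensor structure of the constant term functor is defined by extending the K\"unneth isomorphism across the diagonal.
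\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-Phi}]
Let $\mathscr T$ be the additive category of free representations of $\wh G\times\wh M$. Let $\mathscr F\subset\Rep\wh P$ be the full subcategory formed by their restrictions.

\emph{Step 1: a functor on $K^b(\mathscr F)$.} Let $\mc R$ be the algebra of functions on $(\wh G\times\wh M)/\wh P=\wh G/\wh U$. It is an algebra in $\operatorname{Ind}K^b(\mathscr T)$. Restriction to the open cell shows that it has degrees $\le0$. By Lemma \ref{lem-gr} (b), evaluation at the base point gives a morphism $\mc R\star\Delta\to\Delta$. It is unital and associative by (b) and (c). The spaces of morphisms $\mc R^{\otimes n}\star\Delta\to\Delta$ are discrete, so this extends uniquely to a structure of $\mc R$-module on $\Delta$.

By Frobenius reciprocity, the free $\mc R$-modules $V\otimes\mc R$ form the category $\mathscr F$. So $-\otimes_{\mc R}\Delta$ is an exact $K^b(\mathscr T)$-linear functor $\Psi:K^b(\mathscr F)\to D(\mc Y)$.

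\emph{Step 2: $\Psi$ kills acyclic complexes.} By Lemma \ref{lem-gr} (a) and (c), the restriction of $\gr\circ\Psi$ to $\mathscr F$ is $Q\mapsto\mc S(Q|_{\wh M})$, on objects and on morphisms. This is an exact functor to shifted perverse sheaves. So $\gr\circ\Psi$ kills bounded acyclic complexes. By the first claim of Lemma \ref{lem-gr} (a), so does $\Psi$.

\emph{Step 3: the quotient of $K^b(\mathscr F)$ by acyclic complexes is $D^b(\Rep\wh P)$.} Since $\wh G/\wh U$ is quasi-affine, every representation of $\wh P$ is a quotient of an object of $\mathscr F$. For full faithfulness, it is enough to show that a morphism from $K\in K^b(\mathscr F)$ to a bounded acyclic complex becomes null-homotopic after composition with some quasi-isomorphism $K'\to K$ in $K^b(\mathscr F)$.

By d\'evissage in both variables and duality, we may assume that $K=\one$ and that the acyclic complex is a short exact sequence $Q'\to Q\to Q''$. Up to homotopy, a shifted object of $\mathscr F$ maps nontrivially to this complex only through $Q''$. Choose a surjection $V\to\one$ in $\mathscr F$ such that $V\to\one\to Q''$ lifts to $Q$. Then the Koszul resolution $K'=(\cdots\to\wedge^2V\to V)$ of $\one$ has the required property.

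For essential surjectivity, note that a representation of $\wh P$ is an iterated extension of representations of $\wh M$, and that these have free resolutions of length one.

Thus $\Psi$ descends to $D^b(\Rep\wh P)$. We define $\Phi$ to be its pushforward.
\end{proof}

\subsection{The right adjoint}\label{ssec-adj}

Let $\CT^-:\mc B_G\to\mc B_M$ be the kernel of the correspondence $\mc B_G\leftarrow\mc B_{P^-}\to\mc B_M$, with the shift and twist opposite to those of $\Eis$.

\begin{prop}\label{prop-adj}
Let $\jmath:\mc M\hookrightarrow\mc B_M$ be a finite union of open substacks $\mc B_M^{\le\mu'}$ with $\langle\mu',\alpha\rangle\ge c(1+g+\deg N)$. Then $\Eis\jmath_!$ is adjointable, and its right adjoint is $\jmath^*\CT^-$.
\end{prop}

\begin{proof}
We may assume that all the $\mu'$ have the same projection to $\wh\Lambda_{Z_M}^\Q$. Let $\mc U$ be the union of the $\mc B_G^{\le\mu'}$. Let $\mc Z^1\subset\mc B_P$ and $\mc V\subset\mc B_{P^-}$ be the preimages of $\mc M$. As in Proposition \ref{prop-stratum} (a), $i:\mc Z^1\to\mc U$ is a closed immersion. By \ref{vanishing}, $\pi:\mc Z^1\to\mc M$ is the classifying stack of a smooth group scheme with connected unipotent fibers. So $\pi^*$ is an invertible kernel. Its inverse is the pullback by the smooth surjective section $\mc M\to\mc Z^1$. It remains to treat $i_*$.

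By \ref{vanishing} again, $v:\mc V\to\mc B_G$ is smooth, and $\pi^-:\mc V\to\mc M$ is a tower of torsors under vector bundles. Let $e:\mc M\to\mc V$ be its section. Conjugation by $\omega^{-1}$ extends to an action of the monoid $\mathbb A^1$ on $P^-$. This gives an action on $\Bun_{P^-,N}$ over $\Bun_{M,N}$ which contracts the fibers to the section. The $(q-1)$-th power of the action of $\Gm$ is isomorphic to the action on level structures, up to inversion. Hence $\Bun_{P^-,N}\to\mc B_G$ is invariant under it.

The open substack $v^{-1}(\mc U)$ is $\Gm$-stable and contains the section, so it equals $\mc V$. The closed substack $v^{-1}(\mc Z^1)$ contains the section as an open substack, namely the locus where the reductions to $P$ and $P^-$ are everywhere transversal. The rest of $v^{-1}(\mc Z^1)$ is closed, $\Gm$-stable and disjoint from the section, so it is empty.

Let $K\in D(\mc T\times\mc U)$. Smooth base change and the contraction principle (\cite{Br} Lemma 6) give
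\[
(i^!K)|_{\mc T\times\mc M}\simeq e^!v^*K\simeq\pi^-_!v^*K .
\]
The second isomorphism can be checked smooth-locally on $\mc T\times\Bun_{M,N}$. There the functors have finite cohomological dimension and commute with colimits, so no finiteness condition on $K$ is needed.

It follows that the condition $i^!K=0$ is stable under precomposition by kernels. The triangle with first morphism $i_*i^!K\to K$ then shows that $i^!$ commutes with precomposition. So $i_*$ is adjointable, and the displayed formula identifies the right adjoint.
\end{proof}

\section{Splitting of the deep strata}\label{sec-split}

This section is devoted to the following theorem.

\begin{thm}\label{thm-split}
For $\mu$ deep and every geometric point $\ov x$ of $(X^\circ)^I$, the triangle
\[
\mc H_G^{\le\mu-\check\alpha/r}|_{\ov x}\to\mc H_G^{\le\mu}|_{\ov x}\to\mc H_G^{S(\mu)}|_{\ov x}
\]
splits in the derived category of $\Oe$-modules.
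\end{thm}

Until Section \ref{ssec-end} we put all the paws at one point, and regard $W$ as a representation of the diagonal $\wh G$. Its weights have norm at most $h$.

\subsection{An equivariant function on $\wh P$}

The submodule $W_{\le0}$ is stable under $\wh P$, with quotient $W_0$. Put $\delta(p)=\det(1-\operatorname{Ad}(p)\,|\,\wh{\mf u})$ for $p\in\wh P$.

\begin{lem}\label{lem-f}
There exist an integer $a\ge0$ and a subcoalgebra $C\subset\mc O(\wh P)$, free of finite rank and containing $1$ and $\delta^a$, with the following properties.

(a) Every weight of a $C$-comodule is a sum of $O(h)$ weights of $\wh{\mf u}$.

(b) Let $\wh P$ act on $C$ by conjugation. There is a $\wh P$-morphism $f:W_0\to W_{\le0}\otimes C$ whose projection to $W_0\otimes C$ is $\Id\otimes\delta^a$.
\end{lem}

\begin{proof}
Consider the representations of $\wh P_E$ whose weights are sums of weights of $\wh{\mf u}$ and have degree $\ge-m$. Their matrix coefficients span a finite dimensional subcoalgebra of $\mc O(\wh P_E)$. Let $C_m$ be its intersection with $\mc O(\wh P)$. It is a saturated subcoalgebra, free of finite rank. We have $C_mC_{m'}\subset C_{m+m'}$ and $\delta\in C_{O(1)}$.

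Let $\wh P$ act on $\wh P/\wh M=\wh U$, and use root coordinates on $\wh U$. Each coordinate has a degree $n>0$. The functions of degree $\le n$ form a subrepresentation of $\mc O(\wh U)$, whose dual is a $C_n$-comodule. So the coordinates of degree $n$ of $p\cdot v$ are polynomials in the coordinates of $v$ of degree $\le n$, with coefficients in $C_n$. The coordinates of $v$ of degree exactly $n$ enter linearly, through the action of $p$ on a graded piece of $\wh{\mf u}$.

We can therefore solve $p\cdot v=v$ degree by degree, by Cramer's rule. Where $\delta$ is invertible there is a unique solution $v(p)$, and its coordinates lie in $\delta^{-O(1)}C_{O(1)}$. By uniqueness,
\[
v(bpb^{-1})=b\,v(p)\,b_M^{-1}
\]
for $b\in\wh P$ with image $b_M$ in $\wh M$.

The action of $v\in\wh U$ on $W_0\subset W_{\le0}$ is polynomial of degree $O(h)$ in the coordinates of $v$. So for suitable $a,m=O(h)$, the formula $f(w)(p)=\delta(p)^av(p)w$ defines a map $W_0\to W_{\le0}\otimes C_m$. It is equivariant after inverting $\delta$, by the last display. Since $\delta$ is not a zero divisor on $W\otimes\mc O(\wh P)$, it is equivariant. We take $C=C_m$.
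\end{proof}

\sssec{}\label{algebra}
Let $A=C^*$ be the dual algebra. Let $R$ be $A$, viewed as a representation of $\wh P$ by left multiplication and as a right $A$-module. Matrix coefficients give an isomorphism $R\otimes_AR^*\simeq C$, equivariant for conjugation on $C$.

The degrees of $R$ are $\le0$. Let $e\in A$ be the projector to degree $0$. The only weight of degree $0$ is $0$, so $\wh P$ acts trivially on the quotient $R_0=eA$. Hence $R_0$ has rank one. It is projective over $A$, and $R_0\otimes_AR_0^*=\Oe$.

For an $A$-bimodule $B$, write $\HH(B)=A\otimes^L_{A\otimes A^{\mathrm{op}}}B$. Consider the bimodules
\begin{gather*}
B=R\Hom_{\wh P}(R\otimes W_0,\,W_{\le0}\otimes R),\\
B'=R\Hom_{\wh P}(R\otimes W_0,\,W_0\otimes R_0),\qquad B''=\operatorname{End}_{\Oe}(R_0),
\end{gather*}
with their natural morphisms $B\to B'\leftarrow B''$. Note that $\HH(B'')=\Oe$.

\begin{lem}\label{lem-class}
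There is a class $[f]\in H^0(\HH(B))$ which has the same image in $H^0(\HH(B'))$ as $1\in\HH(B'')$.
\end{lem}

\begin{proof}
Ext groups for $\wh P$ agree with those for a Borel subgroup. So they vanish above a degree that depends only on the weights involved (\cite{Ja} II.4.7 and II.4.10). The terms of the bar complex have their weights in a fixed finite set. Hence $\HH$ commutes with $R\Hom_{\wh P}$ here, and
\begin{align*}
\HH(B)&=R\Hom_{\wh P}(W_0,\,W_{\le0}\otimes C),\\
\HH(B')&=R\Hom_{\wh P}(W_0,\,W_0\otimes(R_0\otimes_AR^*)).
\end{align*}
We take the class of $f$. Let $\chi=2\rho_G-2\rho_M$, viewed as a cocharacter of $\wh M$. The projection $C\to R_0\otimes_AR^*$ sends $\varphi$ to the constant term in $t$ of $\varphi(p\chi(t))$. It sends both $\delta^a$ and $1$ to $1$. The lemma now follows from Lemma \ref{lem-f} (b).
\end{proof}

\subsection{Two complexes on the curve}

\sssec{}\label{setup}
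Let $\mu$ be deep. Consider the immersions
\[
\jmath:\mc M=\mc B_M^{\le\mu}\hookrightarrow\mc B_M,\qquad
\mc Z^1=\mc B_P^{\le\mu}\overset{\iota}{\hookrightarrow}\mc Z=\mc B_G^{S(\mu)}\overset{i}{\hookrightarrow}\mc U=\mc B_G^{\le\mu}.
\]
Write $\He^{\mc U}$, $\He^{\mc Z}$, $\He^{\mc Z^1}$ for the restrictions of the kernel $\He_W$. By Proposition \ref{prop-stratum} (a), $\He^{\mc Z}\iota_*=\iota_*\He^{\mc Z^1}$.

Let $\phi_x(Q):\mc M\to\mc U$ be the restriction of $\Phi_x(Q)$. Put $\varepsilon=i^*\phi_x(\one)$. This kernel is $\iota_*$ composed with an invertible kernel $\mc M\to\mc Z^1$. By Proposition \ref{prop-adj}, $\varepsilon$ and $\iota_*$ are adjointable. Their units are isomorphisms.

The kernel $\Phi_x(Q)$ is an iterated extension of the kernels $\Eis\He_{Q_n,x}$. Suppose that the weights of $Q$ have norm $O(h)$. By \ref{gap}, the stalks of $\Eis\He_{Q_n,x}\jmath_!$ can be nonzero only at $G$-bundles of type $\le^M\mu+\theta$, where $\theta$ is an $M$-dominant weight of $Q_n$. This has three consequences.

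(i) We have $i^*\phi_x(Q)=0$ if $Q_0=0$, and $i^*\phi_x(W_0)=\varepsilon\,\jmath^*\He_{W_0,x}\jmath_!$. In particular, $\phi_x(R)\to\phi_x(R_0)$ identifies with $\phi_x(R)\to i_*i^*\phi_x(R)$, and $i^*\phi_x(R)=\varepsilon\otimes R_0$.

(ii) The weights of $R$ are $\le^G0$. So $\Phi_x(R)\jmath_!$ is extended by zero from $\mc M\times\mc U$, and $\He^{\mc U}_x\phi_x(R)=\phi_x(W\otimes R)$.

(iii) Fix $y\in X^\circ(k)$. The adjointable kernel $\He_{R_n,y}\jmath_!$ is extended by zero from an open substack to which Proposition \ref{prop-adj} applies. By \ref{kernels}, $\Eis\He_{R_n,y}\jmath_!$ is adjointable, with right adjoint $\jmath^*\He_{R_n^*,y}\CT^-$. Hence $\phi:=\phi_y(R)$ is adjointable.

\sssec{}
The algebra $A$ acts on $\phi_x(R)$ on the right and on $\phi^\vee$ on the left. We define two complexes on $X^\circ$, in the variable $x$:
\begin{align*}
\mc K&=\HH\Tr\big(\phi^\vee\,\He^{\mc U}_x\,\phi_x(R)\,F_!\big),\\
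\mc K^0&=\HH\Tr\big(\phi^\vee\,i_*\He^{\mc Z}_x\,i^*\,\phi_x(R)\,F_!\big).
\end{align*}
Restriction to $\mc Z\times\mc Z$ gives a morphism $\mc K\to\mc K^0$. We have $\phi^\vee i_*=(i^*\phi)^\vee=R_0^*\otimes\varepsilon^\vee$. Therefore
\begin{equation}\label{eq-K0}
\mc K^0\simeq\Tr(\varepsilon^\vee\He_x^{\mc Z}\varepsilon F_!)\simeq\Tr(\He_x^{\mc Z^1}F_!).
\end{equation}
By \eqref{eq-trace} and Lemma \ref{lem-good}, all specialization morphisms of $\mc K^0$ are isomorphisms.

We will split $\mc K\to\mc K^0$ at $x=y$. We then move the splitting to $x=F(y)$, where $\mc K$ maps to the cohomology of $\Cht^{\le\mu}$.

\begin{lem}\label{lem-section}
The morphism $\mc K_y\to\mc K^0_y$ has a section.
\end{lem}

\begin{proof}
Put $T=\jmath^*\He_{W_0,y}\jmath_!$. There is a natural morphism $\phi\,T\to\phi_y(R\otimes W_0)$. Functoriality of $\Phi$, \ref{setup} (ii) and adjunction give a morphism of $A$-bimodules
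\[
T\otimes B\to\phi^\vee\phi_y(W\otimes R)=\phi^\vee\He_y^{\mc U}\phi .
\]
By \ref{setup} (i), the morphisms $W\leftarrow W_{\le0}\to W_0$ induce isomorphisms
\[
\He_y^{\mc Z}i^*\phi=i^*\phi_y(W\otimes R_0)\simeq i^*\phi_y(W_0\otimes R_0)=\varepsilon T\otimes R_0 .
\]
So the composition of the first morphism with $\phi^\vee\He^{\mc U}_y\phi\to\phi^\vee i_*\He_y^{\mc Z}i^*\phi$ factors as
\[
T\otimes B\to T\otimes B'\to\phi^\vee i_*i^*\phi_y(W_0\otimes R_0)=\varepsilon^\vee\varepsilon T\otimes B''.
\]
On $T\otimes B''$, the last arrow is the unit of $\varepsilon$, which is an isomorphism. Apply $\HH$ and evaluate at the class $[f]$ of Lemma \ref{lem-class}. We obtain morphisms
\[
T\to\HH(\phi^\vee\He_y^{\mc U}\phi)\to\HH(\phi^\vee i_*\He_y^{\mc Z}i^*\phi)
\]
whose composition is an isomorphism. Now apply $\Tr(-\circ F_!)$.
\end{proof}

\begin{lem}\label{lem-lisse}
All specialization morphisms of $\mc K$ are isomorphisms.
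\end{lem}

\begin{proof}
This property is stable under shifts and colimits. By the bar complex and \ref{setup} (ii), (iii), it is enough to prove it for
\begin{equation}\label{eq-piece}
\Tr\big(\jmath^*\He_{V',y}\,\CT^-\Eis\,\He_{V'',x}\,\jmath_!F_!\big),
\end{equation}
where $V'$ and $V''$ are representations of $\wh M$ whose weights have norm $O(h)$.

Up to shifts, $\CT^-\Eis$ is the pushforward of the constant sheaf on $\mc B_P\times_{\mc B_G}\mc B_{P^-}$. At a point of this stack, let $\mc E_+$ and $\mc E_-$ be the $M$-bundles of the two reductions. The point matters for \eqref{eq-piece} only if both bundles have degree $\deg\mu+O(h)$ and gap at least $\langle\mu,\alpha\rangle-O(h)$.

At such a point the reductions are generically transversal. To see this, let $\mc V$ be the vector bundle attached to a Weyl module of $G$ of highest weight $2\rho_G-2\rho_M$. The reductions give a line subbundle $\mc L_+$ and a line quotient $\mc L_-$ of $\mc V$, with $\deg\mc L_\pm=\deg\mc E_\pm$. They are transversal wherever $\mc L_+\to\mc L_-$ is nonzero. By Lemma \ref{lem-borel}, the kernel of $\mc V\to\mc L_-$ is filtered by line bundles of degree at most $\deg\mc E_--\langle\mu,\alpha\rangle+O(h)$. This is less than $\deg\mc L_+$. So $\mc L_+\to\mc L_-$ is nonzero. The reductions are also transversal along $N$, since both are compatible with the level structure.

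We are thus on an open Zastava space (\cite{BFGM} Section 2). The bundle $\mc E_-$ is a modification of $\mc E_+$ at the points $y_1,\dots,y_m\in X^\circ$ where transversality fails. The relative positions $\lambda_1,\dots,\lambda_m$ are nonzero, and all their conjugates under the Weyl group of $M$ are $\ge^G0$. Summing these conjugates shows that $1+\|\lambda_a\|=O(\deg\lambda_a)$. Hence
\[
\sum_a(1+\|\lambda_a\|)=O(\deg\mc E_--\deg\mc E_+)=O(h).
\]

Stratify by the multiset $\{\lambda_a\}$. There are finitely many strata. Up to a universal homeomorphism, ordering the points $y_a$ is a finite \'etale Galois cover of a stratum. We may pass to this cover, because taking coinvariants is a colimit. The cover maps to the Hecke stack of $M$ with relative positions exactly $(\lambda_a)$. This map is pulled back from the local Hecke stack: its fibers are products of intersections of orbits of the loop groups of $U$ and $U^-$ in $\Gr_G$. The positive loop group of $M$ acts transitively on each $\Gr_M^{\lambda_a}$, with connected stabilizers. So the cohomology sheaves of the pushforward come from constructible sheaves in the variables $(y_a)$.

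The extension by zero of the constant sheaf on $\Gr_M^{\lambda_a}$ is an iterated extension of shifted Satake sheaves bounded by $\lambda_a$. We conclude that \eqref{eq-piece} is built by shifts and colimits from complexes
\[
\operatorname{pr}_!\big(\mc G\otimes\mc H_M^{\le\mu}|_{\{y\}\times(X^\circ)^m\times X^\circ}\big),\qquad \operatorname{pr}:(X^\circ)^m\times X^\circ\to X^\circ .
\]
Here $\mc G$ is a constructible complex on $(X^\circ)^m$, and $\mc H_M^{\le\mu}$ is attached to a representation $V$ of $\wh M^{m+2}$ with $|V|=O(h)$.

By Lemma \ref{lem-good} for $M$, this complex is good. Consider a simple subquotient of one of its cohomology sheaves. After a finite \'etale cover of the last factor, it is pulled back from $(X^\circ)^m$. So its contribution to $\operatorname{pr}_!$ is lisse, by base change. Since $\operatorname{pr}_!$ has finite cohomological dimension, the lemma follows.
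\end{proof}

\begin{lem}\label{lem-local}
For $x\in X^\circ(k)$, the counit of $\iota_*$ induces an isomorphism from $\Tr(\He_x^{\mc Z}F_!\,\iota_*\iota_*^\vee)$ onto the direct summand of $\Tr(\He_x^{\mc Z}F_!)$ that corresponds to $\Cht_{P,N}^{\le\mu}$ in Proposition \ref{prop-stratum} (b).
\end{lem}

\begin{proof}
The projection to this summand is obtained by replacing $\He^{\mc Z}$ with $\iota_*\He^{\mc Z^1}\iota^*$. This does not change the source, since $\He^{\mc Z}\iota_*=\iota_*\He^{\mc Z^1}$. Moreover the counit $\iota^*\iota_*\iota_*^\vee\iota_*\to\iota^*\iota_*$ is an isomorphism. So the component in this summand is an isomorphism. We must show that the other components vanish.

The counit factors through any open neighborhood of $\mc Z^1$. So we may replace $\mc Z$ by the big cell
\[
[(U_N^-\times\Bun_{P,N}^{\le\mu})/\Gm].
\]
By Proposition \ref{prop-stratum} (a), Hecke modifications preserve the coordinate $v\in U_N^-$. Let $t\cdot v$ denote the contracting action of $t\in\mathbb A^1$. Deform $F$ to the family
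\[
F_t(v,\mc P)=(t\cdot F(v),F(\mc P)).
\]
The counit gives a morphism $\Tr(\He_x^{\mc Z}F_{t!}\,\iota_*\iota_*^\vee)\to\Tr(\He_x^{\mc Z}F_{t!})$ of complexes on $\mathbb A^1$. Its source is constant, because $F_t\,\iota=\iota F$.

As in \eqref{eq-trace}, its target is the tensor product of a constant complex with the $!$-pushforward of $\Lambda$ from
\[
Y=\{(t,v): v=t\cdot F(v)\}.
\]
The scheme $Y$ is \'etale over $\mathbb A^1$, and the section $v=1$ is open and closed in it. The rest of $Y$ lies over $\Gm$. It becomes a trivial finite cover after the substitution $t=z^{1-q}$, with solutions $v=z\cdot v_0$ for $v_0\in U^-(\mc O_N)\smallsetminus\{1\}$. So the corresponding summand of the target is the extension by zero of a complex on $\Gm$ that becomes constant on a Kummer cover. Such a complex has no cohomology on $\mathbb A^1$. Hence every morphism to it from a constant complex is zero. Now put $t=1$.
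\end{proof}

\subsection{Proof of Theorem \ref{thm-split}}\label{ssec-end}

Let $x=F(y)$. By Lemmas \ref{lem-section} and \ref{lem-lisse}, $\mc K_x\to\mc K_x^0$ has a section. By Proposition \ref{prop-Phi}, there is an $A$-linear isomorphism $\phi_x(R)F_!\simeq F_!\phi$. Cyclicity of the trace then gives
\[
\mc K_x\simeq\Tr\big(\He_x^{\mc U}F_!\,(\phi\otimes_A\phi^\vee)\big),
\]
and similarly for $\mc K^0_x$. The counit $\phi\otimes_A\phi^\vee\to\Id$ gives a commutative square
\[
\xymatrix{
\mc K_x\ar[r]\ar[d]&\Tr(\He_x^{\mc U}F_!)\ar[d]\\
\mc K_x^0\ar[r]&\Tr(\He_x^{\mc Z}F_!).
}
\]
The lower arrow is induced by the counit of $i^*\phi=\varepsilon\otimes R_0$. So it is the morphism of Lemma \ref{lem-local}, up to an isomorphism of its source.

It follows that the inclusion of the summand attached to $\Cht_{P,N}^{\le\mu}$ lifts to $\Tr(\He_x^{\mc U}F_!)$. We remove the factor $R\Gamma_c(B\Fq^\times,\Lambda)$ of \eqref{eq-trace} by passing to its summand $\Lambda$. Then we translate the lift by representatives of $G(\mc O_N)/P(\mc O_N)$. By Proposition \ref{prop-stratum} (b), this gives a section of
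\[
\mc H_G^{\le\mu}\otimes^L\Lambda\to\mc H_G^{S(\mu)}\otimes^L\Lambda
\]
at the point $(x,\dots,x)$. By Lemma \ref{lem-good}, there is a section at every geometric point $\ov x$.

So the connecting morphism of the triangle at $\ov x$ is divisible by $\ell^s$ for every $s$. A complex of $\Oe$-modules is the sum of its shifted cohomology groups, and here these are of finite type. Thus the connecting morphism lies in a product of $\Oe$-modules of finite type, and it must be zero. \qed

\section{Effective finiteness}\label{sec-main}

We now prove Theorem \ref{thm-main}. We return to the quotient by $\Xi$ and to coweights in $\frac1r\wh R_{G^{\mathrm{ad}}}$. We write $S_\alpha(\mu)$ and $\omega_\alpha$ to show the dependence on $\alpha$. By Theorem \ref{thm-split}, for $\mu'$ deep and every simple root $\alpha$ there is a split exact sequence
\begin{equation}\label{eq-ses}
0\to H^{j,\le\mu'-\check\alpha/r}\to H^{j,\le\mu'}\to H^{j,S_\alpha(\mu')}\to0 .
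\end{equation}

\subsection{Injectivity and cuspidal cohomology}

\sssec{Proof of (a)}
Apply \eqref{eq-ses} along the sequence of \ref{chain}, where $\mu_n-\mu_{n-1}=\check\alpha_n/r$. We obtain
\[
H^j\simeq H^{j,\le\mu}\oplus\bigoplus_{n\ge1}H^{j,S_{\alpha_n}(\mu_n)} .
\]
From now on we view $H^{j,\le\mu'}$ as a submodule of $H^j$ when $\mu'$ is deep.

\sssec{}\label{top}
Suppose that the constant term morphisms of \cite{X3} Section 2.3 are defined at $\ov x$. Let $\mu'$ be deep, and let $\nu$ be its projection to $\wh\Lambda^\Q_{Z_M/Z_G}$. On $H^{j,\le\mu'}$, the components of the constant term along $P$ with index $>\nu$ vanish. In the notation of \cite{X3}, the component of index $\nu$ is the composition
\[
H^{j,\le\mu'}\to H^{j,S_\alpha(\mu')}\to H_M^{\prime\,j,\le\mu',\nu}\to H_M^{\prime\,j,\nu}.
\]
The middle arrow is an isomorphism by Proposition \ref{prop-stratum} (c). The last arrow is injective by (a) for $M$. So the kernel of this component is exactly $H^{j,\le\mu'-\check\alpha/r}$.

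\sssec{Proof of (b)}
Let $a\in H^{j,\mathrm{cusp}}$. Consider the coweights $\mu'\ge\mu$ such that $\langle\mu'-\mu,\beta\rangle\ge-2$ for all simple roots $\beta$ and $a\in H^{j,\le\mu'}$. They exist, and they are deep. Choose a minimal one.

Suppose that $\mu'-\mu=\sum n_\beta\check\beta$ is nonzero. Its norm for an invariant positive form is positive. So there is a simple root $\alpha$ with $n_\alpha>0$ and $\langle\mu'-\mu,\alpha\rangle>0$. Then $\mu'-\check\alpha/r$ satisfies the same inequalities as $\mu'$. Since $a$ is cuspidal, \ref{top} gives $a\in H^{j,\le\mu'-\check\alpha/r}$. This contradicts minimality. Hence $\mu'=\mu$.

\subsection{Hecke generators and torsion}

\sssec{}\label{induction}
Choose $b=ch$ such that \eqref{eq-ses}, (a) and \ref{top} hold for $b$-deep coweights. Let $d\ge1$, and let $\mu$ be $(b+2+d\max_\alpha\langle\omega_\alpha,\alpha\rangle)$-deep.

Let $\mu'$ be $b$-deep with $\mu'\not\le\mu$. Then $\mu-\mu'$ is not dominant, so $\langle\mu',\alpha\rangle>\langle\mu,\alpha\rangle$ for some $\alpha$. The coweights $\mu'-\check\alpha/r$ and $\mu'-d\omega_\alpha$ are then $b$-deep and smaller than $\mu'$. This allows an induction on $\langle\mu',2\rho_G\rangle$.

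\sssec{Proof of (c)}
The Hecke algebra acts over all of $(X^\circ)^I$ (\cite{X3} Section 7.2). By Lemma \ref{lem-good} and Nakayama's lemma, the specialization morphisms of the deep truncations are isomorphisms. So we may assume that $\ov x$ is generic.

Take $d=\deg u$, and take $\mu'$ and $\alpha$ as in \ref{induction}. Let $T_\alpha\in\mathscr H_u$ be the double coset operator for the modifications of type $\omega_\alpha$ at $u$. It sends $H^{j,\le\mu'-d\omega_\alpha}$ into $H^{j,\le\mu'}$. We argue as in \cite{X2}. By \cite{X3} Section 4.2, the constant term morphism intertwines $T_\alpha$ with its Satake transform. The term of highest degree in this transform is a power of $q$ times the central translation by $\omega_\alpha$ at $u$. This translation is an isomorphism $\Cht_M^{\le\mu'-d\omega_\alpha}\simeq\Cht_M^{\le\mu'}$. By \ref{top} and the surjectivity in \eqref{eq-ses}, we get
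\[
H^{j,\le\mu'}=T_\alpha H^{j,\le\mu'-d\omega_\alpha}+H^{j,\le\mu'-\check\alpha/r}.
\]
By induction, $H^{j,\le\mu'}\subset\mathscr H_u\cdot H^{j,\le\mu}$ for every $b$-deep $\mu'$.

\sssec{Proof of (d)}
Take $d=1$ in \ref{induction}. The curve $X$ has a divisor of degree one over $\Fq$ that is disjoint from $N$. Central translation by $\omega_\alpha$ along this divisor, together with Proposition \ref{prop-stratum} (c), gives
\[
H^{j,S_\alpha(\mu')}\simeq H^{j,S_\alpha(\mu'-\omega_\alpha)}.
\]
By \eqref{eq-ses}, $H^{j,\le\mu'}$ is therefore isomorphic to a direct summand of $H^{j,\le\mu'-\check\alpha/r}\oplus H^{j,\le\mu'-\omega_\alpha}$. If instead $\mu'\le\mu$, then $H^{j,\le\mu'}$ is a direct summand of $H^{j,\le\mu}$, by (a).

By induction, for every $b$-deep $\mu'$, each indecomposable summand of $H^{j,\le\mu'}$ is isomorphic to a summand of $H^{j,\le\mu}$. The decomposition in the proof of (a) gives (d). This completes the proof of Theorem \ref{thm-main}. \qed

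\section{Lower bounds}\label{sec-lower}

In this section we prove Proposition \ref{prop-lower}. It is enough to work with $E$-coefficients (\cite{X3} Section 6.2). The groups have semisimple rank one, and we identify $\mu$ with $\langle\mu,\alpha\rangle$.

\subsection{Dependence on the weight}

Let $G=PGL_2$, $X=\mathbb P^1$ and $N=\emptyset$. Let $I$ be a singleton and $W=\operatorname{Sym}^{2n}$ with $n\ge1$, so that $|W|=2n+1$. Every class in $H^2$ is cuspidal, because the stacks of shtukas for the torus have dimension $0$. So the next lemma shows that both (b) and (c) fail for $\mu<n-1$.

\begin{lem}
We have $H^2\ne0$, and $H^{2,\le\mu}=0$ for $\mu<n-1$.
\end{lem}

\begin{proof}
Put $\mc E_a=\mc O(a)\oplus\mc O$ for $a\ge0$. Let $K_m(a,b)$ be the stalk at $(\mc E_a,\mc E_b)$ of the Hecke kernel of $\operatorname{Sym}^m$ on $\Bun_G$. It is the compactly supported cohomology of the variety of modifications, with coefficients $E[m]$. We claim that $K_m(a,b)$ lies in degrees $\ge m+3$, and that degree $m+3$ occurs if $m-a-b$ is even and nonnegative.

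Let $a=b=0$. For odd $m$ the variety is empty. For even $m$ it is the product of $G$ with a rationally smooth cone of dimension $m$. So $K_m(0,0)=R\Gamma_c(G)[-m]$, and the claim holds.

Tensoring with the standard representation gives
\[
K_{m-1}(a,b)\oplus K_{m+1}(a,b)=R\Gamma(\mathbb P^1,K_m(-,b))[1],
\]
where $\mathbb P^1$ parametrizes the elementary modifications of $\mc E_a$. If $a=0$, they are all isomorphic to $\mc E_1$. If $a>0$, one of them is $\mc E_{a+1}$. The others are isomorphic to $\mc E_{a-1}$ and contribute $K_m(a-1,b)[-1]$, which lies in degrees $\ge m+4$ by induction. In both cases $K_m(a+1,b)$ lies in degrees $\ge m+3$, and
\[
H^{m+3}K_m(a+1,b)=H^{m+2}K_{m-1}(a,b).
\]
The same holds with $a$ and $b$ exchanged. This proves the claim.

The stratum of $\Cht$ of type $a$ is the quotient of the variety of modifications from $\mc E_a$ to itself by $\operatorname{Aut}\mc E_a$. The compactly supported cohomology of this connected group begins in degree $2a+3$. So for $a\le n$, the cohomology of the stratum begins exactly in degree $2n-2a$. Hence $H^{2,\le\mu}=0$ for $\mu<n-1$, and $H^{2,\le n-1}\ne0$.

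It remains to see that the strata with $a\ge n$ have no $H^1$. A modification is a $2\times2$ matrix of polynomials with nonzero constant determinant, modulo scalars. Its diagonal entries have degree $\le n$, and its other entries have degrees $\le n+a$ and $\le n-a$. The triangular matrices form $\Gm\times\mathbb A^{n+a+1}$, and their quotient contributes in degree $0$ only. The remaining matrices exist only if $a=n$. They form $\Gm\times\mathbb A^{2n+2}$, and their quotient contributes in degree $2$ only. So $H^{2,\le n-1}$ injects into $H^2$.
\end{proof}

\subsection{Dependence on the genus, the level and the place}

\sssec{}
Let $G=GL_2$ and $I=\emptyset$. If $g\ge2$ and $q$ is large, there is an everywhere unramified cuspidal eigenform $\varphi$ (\cite{Dr}). After a twist, it is invariant under $\Xi$. Its first Whittaker coefficient is nonzero. So $\varphi(\mc E)\ne0$ for some extension
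\[
0\to\Omega_X\to\mc E\to\mc O_X\to0 .
\]
For a bundle $\mc E'$ with a level structure on $N$, evaluate $\varphi$ on the kernel of the first coordinate $\mc E'\to\mc O_N$. This defines a cusp form of level $N$, since it is a right translate of $\varphi$. It is nonzero on the pushout of $\mc E$ along $\Omega_X\to\Omega_X(N)$, with a suitable level structure. That bundle has type $2g-2+\deg N$. So (b) requires $\mu\ge2g-2+\deg N$.

\sssec{}
Let $G=PGL_2$, $X=\mathbb P^1$, $N=\emptyset$ and $I=\emptyset$. Then $H^0$ has a basis formed by the characteristic functions $e_a$ of the bundles $\mc E_a$, and $\mathscr H_u$ is generated by one operator $T_u$. The leading term of $T_u^me_a$ is a nonzero multiple of $e_{a+m\deg u}$. For $a<\deg u-1$ these leading terms are distinct, and none of them is a multiple of $e_{\deg u-1}$. So (c) requires $\mu\ge\deg u-1$. This completes the proof of Proposition \ref{prop-lower}. \qed

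\end{document}
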